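\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\newtheorem{corollaryA}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
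\newcommand{\fX}{\mathfrak{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Sel}{\mathrm{Sel}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\title[The strong Stark conjecture for ring class characters]{The strong Stark conjecture for ring class characters of quartic CM-fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the strong Stark conjecture, at every prime, for all ring class characters of quartic CM-fields. The $L$-series of the non-trivial characters vanish to order two at $s=0$. We construct their Rubin--Stark elements as cup products on Hilbert modular surfaces. For CM-fields of larger degree we reduce the corresponding statement to Rubin's conjecture for ring class extensions.
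\end{abstract}

\maketitle

\section*{Introduction}

The Dedekind zeta function of a number field factors into Artin $L$-series, and one expects the class number formula to factor with it. For an Artin character $\chi$ let $A(\chi)$ be the quotient of Tate's regulator by the leading term of the $L$-series at $s=0$. Stark's conjecture \cite{Ta} asserts that $A(\chi^\sigma)=A(\chi)^\sigma$ for all automorphisms $\sigma$ of $\C$. Chinburg's strong Stark conjecture \cite{Ch} adds that $A(\chi)$ generates the $q$-index $q(\check\chi)$, a fractional ideal of $\Q(\chi)$ built from units and class groups.

Nickel \cite{Ni} deduced from work of Dasgupta and Kakde \cite{DK} that the $p$-part of the strong conjecture holds for totally odd characters and odd $p$. Dasgupta, Kakde and Silliman \cite{DKS} have since supplied the case $p=2$. For these characters the $L$-series does not vanish at $s=0$, so no regulator of units occurs. When it does vanish, the conjecture is known for rational-valued characters \cite{Ta}, for abelian extensions of $\Q$ \cite{RW, BG, Fl}, and in many cases for abelian extensions of imaginary quadratic fields \cite{Bl, BH}. Radchenko and Wheeler \cite{RaW} have recently shown that the Stark--Shintani invariants of real quadratic fields, which belong to simple zeros, are algebraic.

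We extend the strong Stark conjecture to a family of characters with double zeros. Let $K$ be a CM-field with maximal totally real subfield $F$. A \emph{ring class character} of $K$ is an id\`ele class character of finite order that is trivial on the id\`eles of $F$. A \emph{ring class extension} is a finite abelian extension of $K$ cut out by such characters.

\begin{theoremA}\label{thm:main}
Let $K$ be a quartic CM-field. Then Stark's conjecture and the strong Stark conjecture hold for every ring class character of $K$.
\end{theoremA}

No prime is excluded. In particular, the theorem covers $p=2$ and the primes that divide the discriminant of $K$, the conductor of the character or its order. The field $K$ need not be Galois over $\Q$. Together with \cite{Ni, DKS} we obtain the following.

\begin{corollaryA}\label{cor:main}
Let $F$ be a real quadratic field.
\begin{enumerate}
\item The strong Stark conjecture holds for every Artin character of $G_F$ each of whose irreducible constituents is totally odd or belongs to a representation $G_F\to \mathrm{O}_2(\R)$ with totally odd determinant.
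\item Let $L$ be a ring class extension of a quartic CM-field containing $F$, and let $\mathfrak M\supseteq\Z[\Gal(L/F)]$ be a maximal order. Then the equivariant Tamagawa number conjecture holds for the pair $(h^0(\Spec(L)),\mathfrak M)$.
\end{enumerate}
\end{corollaryA}

Theorem \ref{thm:main} follows from two further results. For a prime $p$ let $\chi_0$ denote the prime-to-$p$ part of a character $\chi$. If $G$ is a finite abelian group, let $e_p\in\Z_{(p)}[G]$ be the sum of the idempotents of all $\chi$ with $\chi_0^2\neq1$. The Rubin--Stark element $\eta_{L,S}$ and Rubin's lattice $\bigcap^nE_L$ are recalled in \S\ref{subsec:RS}.

\begin{theoremA}\label{thm:RS}
Let $K$ be a quartic CM-field and $L/K$ a ring class extension. Let $S$ be a finite set of places of $K$, stable under $\Gal(K/F)$, that contains the archimedean and the ramified places. Then $e_p\eta_{L,S}\in\Z_{(p)}\otimes\bigcap^2E_L$ for every prime $p$.
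\end{theoremA}

\begin{theoremA}\label{thm:ES}
Let $K$ be a CM-field of degree $2n\geq4$. Suppose that $e_p\eta_{L,S}\in\Z_{(p)}\otimes\bigcap^nE_L$ for all $L$, $S$ and $p$ as in Theorem \ref{thm:RS}. Then the strong Stark conjecture holds for every ring class character of $K$.
\end{theoremA}

The hypothesis of Theorem \ref{thm:ES} is part of Rubin's conjecture \cite{Ru}. We have not been able to prove it for $n>2$. Nor do we prove the equivariant Tamagawa number conjecture for the integral group ring.

For Theorem \ref{thm:RS} we show that theta series of weight one which are anti-holomorphic in one variable define classes in the coherent $H^1$ of a Hilbert modular surface, with logarithms of units as periods. Horawa \cite{Ho} conjectured such a statement and explained its relation to Stark's conjecture. The cup product of two of these classes is a Petersson norm; this step needs $n=2$. We obtain the units by multiplying with holomorphic theta series and evaluating Green functions at CM-points. Over $\Q$ this idea is due to Viazovska \cite{Vi} and Ehlen \cite{Eh}; see also \cite{DL}. Our comparison of two Green functions is a variant of a result of Ehlen and Sankaran \cite{ES}, and the local heights are modelled on \cite{GZ, YZZ}. The cup product is computed on a surface whose level is prime to $p$ and to the conductor, and this is why we lose no prime.

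The proof of Theorem \ref{thm:ES} is an Euler system argument. It borrows the specialization method of Mazur and Rubin \cite{MR}, patching in the manner of Taylor and Wiles \cite{TW}, and the use of auxiliary extensions to cancel Euler factors from \cite{BBDS, DKS}.

\subsection*{Notation and conventions}
We have $[F:\Q]=n\geq2$, and $n=2$ in \S\S\ref{sec:theta}--\ref{sec:units}. We write $\hat M=M\otimes\hat\Z$, and $\one_M$ for the characteristic function of the closure of a lattice $M$. The letter $\mathrm N$ denotes the norm from $K$ to $F$ or a reduced norm. The absolute norm of an ideal is $|\fc|$, and $d_F$, $d_K$ are the absolute discriminants. We fix a prime $p$ and an embedding of $\Qb\subset\C$ into $\Qb_p$, with valuation ring $\cO\subset\Qb$.

\section{The conjectures}

\subsection{Ring class fields}
For an ideal $\fc$ of $F$ let $L_\fc$ be the ring class field of the order $O_\fc=O_F+\fc O_K$. Put
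\[
T=\{t\in\hat K\mid \mathrm Nt=1\},\qquad K^1=K\cap T,\qquad U_\fc=\{\lambda/\bar\lambda\mid\lambda\in\hat O_\fc^\times\}.
\]
By Hilbert's Theorem 90, $\lambda\mapsto\lambda/\bar\lambda$ identifies $\Gal(L_\fc/K)$ with $T/K^1U_\fc$.

Let $L/K$ be a ring class extension with group $G$. The complex conjugation $c_w\in\Gal(L/F)$ at an archimedean place $w$ acts on $G$ by inversion. In particular $L(s,\chi)=L(s,\chi^{-1})$. We put $\Log_w(a)=-\log|a|_w$, where $|\cdot|_w$ is the square of the usual absolute value, and extend this map linearly.

\begin{lemma}\label{lem:Baker}
Let $\chi^2\neq1$ and $a\in e_\chi(\Qb\otimes L^\times)$. Let $E\subseteq L^\times$ be a $\Gal(L/F)$-stable subgroup. If $\Log_w(a)\in\Log_w(\Qb\otimes E)$, then $a\in\Qb\otimes E$. In particular, $\Log_w$ is injective on $e_\chi(\Qb\otimes L^\times)$.
\end{lemma}

\begin{proof}
Logarithms of algebraic numbers that are linearly independent over $\Q$ remain so over $\Qb$ \cite{Ba}. Hence $\Log_w(a-a')=0$ implies $(1+c_w)(a-a')=0$. Thus $(1+c_w)a\in\Qb\otimes E$, and $a=e_\chi(1+c_w)a$.
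\end{proof}

\subsection{Rubin--Stark elements}\label{subsec:RS}
Put $E_L=O_L^\times/\mu_L$. Fix places $w_1,\dots,w_n$ of $K^{\mathrm{ab}}$ above the archimedean places of $K$. The exterior product of the maps $u\mapsto\sum_g\Log_{gw_i}(u)g$ is a map $\Reg:\R\otimes\bigwedge^n_{\Z[G]}E_L\to\R[G]$, which is bijective away from the trivial character. We define $\eta_{L,S}$ by
\[
\chi(\Reg\eta_{L,S})=\lim_{s\to0}s^{-n}L_S(s,\chi)\qquad(\chi\neq1).
\]
Rubin's lattice $\bigcap^nE_L$ consists of all $\eta\in\Q\otimes\bigwedge^n_{\Z[G]}E_L$ such that $(\phi_1\wedge\dots\wedge\phi_n)(\eta)\in\Z[G]$ for all $\phi_i\in\Hom_G(E_L,\Z[G])$.

For $n=2$ the map
\begin{equation}\label{eqn:tensor}
u\wedge u'\mapsto\sum_{g\in G}(gu\otimes g^{-1}u'-gu'\otimes g^{-1}u)
\end{equation}
identifies $\Q\otimes\bigwedge^2_{\Z[G]}E_L$ with the antisymmetric tensors $\Xi\in\Q\otimes E_L\otimes E_L$ that satisfy $(g\otimes1)\Xi=(1\otimes g)\Xi$ for all $g$. Integral tensors correspond to elements of Rubin's lattice. The norm to a subfield $L^H$ becomes $N_H\otimes1$. If we put $\Xi(w,w')=(\Log_w\otimes\Log_{w'})(\Xi)$, then $\Reg\Xi=\sum_g\Xi(w_1,gw_2)g$.

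\subsection{The strong Stark conjecture}\label{subsec:SSC}
Let $S$ be as in Theorem \ref{thm:RS}, with finite part $S_f$. Let $C_{L,S}=R\Gamma(O_{L,S},\Z_p(1))$, computed in the flat topology. This is a perfect complex of $\Z_p[G]$-modules whose formation commutes with passage to quotients of $G$. We have $H^1=\Z_p\otimes O_{L,S}^\times$, and localization gives an exact sequence
\begin{equation}\label{eqn:H2}
0\to\Z_p\otimes\mathrm{cl}_{L,S}\to H^2\to\bigoplus_{w\in S_f(L)}H^2(L_w,\Z_p(1))\to\Z_p\to H^3\to0.
\end{equation}

Fix a ring class character $\chi_0$ of order prime to $p$ with $\chi_0^2\neq1$. Let $A$ be a local ring, finite over $\Z_p$, and let $\rho:G\to A^\times$ lift the reduction of $\chi_0$. Since $\chi_0$ occurs in neither $\mu_L$ nor $\Z_p$, the complex $C=C(\rho,S)=C_{L,S}\otimes^{\mathbb L}_\rho A$ is represented by a map $\partial:P\to A^d$ in degrees $1$ and $2$, with $P$ free of rank $d+n$.

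Let $\bigcap^nC\subseteq\bigwedge^nP$ be the common kernel of the contractions with the coordinates $\partial_1,\dots,\partial_d$. It contains the vector $m=m(\rho,S)$ of maximal minors, that is, the image of a basis of $\bigwedge^{d+n}P$ under $\partial_1\wedge\dots\wedge\partial_d$. Two representatives of $C$ differ by trivial summands, so $\bigcap^nC$ and its submodule $Am$ depend only on $C$.

If $e_p\eta_{L,S}\in\Z_{(p)}\otimes\bigcap^nE_L$, then the inclusion of $H^1$ into $P$ over the group ring, followed by base change, gives an element $\eta(\rho,S)\in\bigcap^nC$. The following reformulation is standard.

\begin{prop}\label{prop:reform}
Let $\chi$ be a ring class character with $\chi_0^2\neq1$ and let $L$ be the field it cuts out. Let $S$ consist of the archimedean and the ramified places, and take $A=\Z_p[\chi]$. Suppose that $e_p\eta_{L,S}\in\Z_{(p)}\otimes\bigcap^nE_L$. Then Stark's conjecture holds for $\chi$, and $\eta(\chi,S)=f_\chi\, m(\chi,S)$ for some $f_\chi\in\Q_p(\chi)^\times$. Up to a sign independent of $\chi$, the valuation of $f_\chi$ is that of $A(\chi)q(\check\chi)^{-1}$.
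\end{prop}

\begin{proof}
The series $L_S(s,\chi)$ vanishes to order exactly $n$, and $H^2(C(\chi,S))$ is finite. The first claim is \cite[Proposition 2.3]{Ru}. The ideal $A(\chi)q(\check\chi)^{-1}$ is the $\chi$-component of the equivariant Tamagawa number \cite[\S2.2]{Bu}. The latter compares the zeta element with a basis of the determinant of a complex that differs from $C(\chi,S)$ by a shift and by the free module on $w_1,\dots,w_n$ \cite[\S\S2--3]{BKS}. The canonical map from this determinant to $\bigwedge^nP$ sends the zeta element to $\eta(\chi,S)$ and a basis to $m(\chi,S)$; see \cite[Theorem 5.14]{BKS} and its proof.
\end{proof}

\section{Theta series}\label{sec:theta}

\subsection{Hilbert modular surfaces}\label{subsec:HMS}
Let $\sigma_1,\sigma_2$ be the real embeddings and $\mathfrak d$ the different of $F$. Fix $b\in F^\times$ of negative norm and put $\fa=b^{-1}\mathfrak d^{-1}$. Let $\Gamma(1)\subset\SL_2(F)$ be the stabilizer of the lattice $\fa\oplus O_F$, with principal congruence subgroups $\Gamma(N)$. For $\tau\in\HH^2$ we write $y_i=\mathrm{Im}\,\tau_i$ and $q^m=\exp(2\pi i\sum\sigma_i(m)\tau_i)$. If $m_1,m_2$ is a basis of $bO_F$, we put
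\[
\Omega=d\log q^{m_1}\wedge d\log q^{m_2}=\pm(2\pi i)^2\,|bO_F|\,d_F^{1/2}\,d\tau_1\wedge d\tau_2.
\]
We use the following facts for $N\geq3$; see \cite{Ra, DP, Chai, Di}, and \cite{Ha} for (H2).

\begin{enumerate}
\item[(H1)] The surface $Y(N)=\Gamma(N)\backslash\HH^2$ has a smooth toroidal compactification $X(N)$, with boundary $D$ and line bundle $\omega$ of forms of parallel weight one. Multiplication by $\Omega$ identifies $\omega^2(-D)$ with the canonical bundle. All this is defined over $\Q$, and the rational modular forms are those with rational Fourier coefficients. The action of $\mathrm{GL}_2(F)^+$ on the cohomology of the tower is defined over $\Qb$.
\item[(H2)] Rapidly decreasing $(0,\ast)$-forms give a fine resolution of $\omega^k(-D)$. The trace on $H^2(X(N),\omega^2(-D))$ is $\alpha\mapsto\pm(2\pi i)^{-2}\int_{Y(N)}\alpha\wedge\Omega$.
\item[(H3)] If $p\nmid N$, there is a proper flat normal model $\cX(N)$ over $\cO$, which is a local complete intersection with integral special fibre. Its open part $\cY(N)$ carries an abelian scheme $\mathcal A$ with complex fibres $\C^2/(\fa+O_F\tau)$, and $\omega$ is ample on $\cY(N)$. The maps $\cY(N')\to\cY(N)$ are finite \'etale Galois covers. The sections of $\omega^k$ on $\cY(N)$, or on $\cX(N)$, are the modular forms with Fourier coefficients in $\cO$.
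\end{enumerate}

The isomorphism in (H1) identifies $\omega^2(-D)$ with the dualizing sheaf of $\cX(N)$, because it does so on the generic fibre and near the cusp $\infty$. Hence the trace maps $H^2(\cX(N),\omega^2(-D))$ to $\cO$.

\subsection{Holomorphic theta series}
For a quadratic space $(V,Q)$ of even dimension over $F$, let $\cS(\hat V)$ be the Schwartz space with the Weil representation of $\SL_2(\hat F)$. If $V$ is totally positive, put $\theta(\varphi)=\sum_{x\in V}\varphi(x)q^{Q(x)}$. Then $\theta(\varphi)|\gamma=\theta(\gamma^{-1}\varphi)$ for $\gamma\in\SL_2(F)$.

Call a finite-dimensional subspace of $\cS(\hat V)$ \emph{admissible} if it is $\Gamma(1)$-stable and spanned by $\Z$-valued functions. If $\Lambda$ is a lattice with $Q(\Lambda)\subseteq bO_F$ and $\Lambda^\sharp$ is its dual for $b^{-1}Q$, then the functions on $\Lambda^\sharp/\Lambda$ form an admissible space. Call $\Lambda$ \emph{$b$-modular} if $\Lambda^\sharp=\Lambda$. Then $\one_\Lambda$ is $\Gamma(1)$-invariant.

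From now on $V=F\otimes E_8$. This space is split at all finite places, so it contains a $b$-modular lattice $\Lambda$. By the Hasse--Minkowski theorem we may write $V=(K,\mathrm N)\oplus K^\perp$. We let $T$ act on the first summand.

\begin{lemma}\label{lem:zeros}
Let $\Sigma$ be a finite set of primes and let $\varphi_\Sigma\neq0$ be a $\Z$-valued Schwartz function on $\prod_{\ell\in\Sigma}V\otimes\Q_\ell$. Consider the series $\theta(\varphi_\Sigma\otimes\varphi^\Sigma)$ with $\Z$-valued $\varphi^\Sigma$.
\begin{enumerate}
\item Finitely many of them have no common zero on $\HH^2$.
\item Suppose that $p\notin\Sigma$ and $p\nmid\varphi_\Sigma$. Then finitely many of them, all with component $\one_\Lambda$ at $p$, have no common zero on $\cY(N)$ for some $N$ prime to $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (2); the same argument over $\C$ gives (1). We enlarge $N$ as needed. Let $\pi:\mathcal B=\mathcal A\otimes_{O_F}\Lambda\to\cY(N)$. Its complex fibres are $(V\otimes_\Q\C)/(\fa\Lambda+\Lambda\tau)$, and $\fa\Lambda$ is the $\Z$-dual of $\Lambda$. Put
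\[
\vartheta(\varphi;z)=\sum_{x\in V}\varphi(x)q^{Q(x)}\exp(2\pi i\Tr(x,z)).
\]
Then $\vartheta(\one_\Lambda;z)$ is Riemann's theta function, and its divisor is $\Gamma(1)$-invariant. It defines a rigidified symmetric line bundle $\cL$ on $\mathcal B_\C$ that induces a principal polarization. As the base is normal, the polarization extends to $\mathcal B$. So does $\cL$, since the symmetric bundles inducing it form a finite scheme over the base.

For a torsion point $P=\alpha\tau+\alpha'$ of order prime to $p$ put $\varphi_P(x)=\varphi(x-\alpha)\exp(2\pi i\Tr(x,\alpha'))$. A prime-to-$p$ power of $P^\ast\cL$ is canonically trivial. In a root of this trivialization, the value of $\vartheta(\varphi;\cdot)$ at $P$ is $\theta(\varphi_P)$ up to a root of unity \cite{Mu}.

Fix a prime $\ell'\notin\Sigma\cup\{p\}$. The points of $\ell'$-power order are dense in every fibre of $\mathcal B$. So evaluation at finitely many of them gives sections that generate $(\pi_\ast\cL)^{-1}$. Sending these sections to the integral forms $\theta((\one_\Lambda)_P)$ defines a map $(\pi_\ast\cL)^{-1}\to\omega^4$. It is an isomorphism over $\C$. It is non-zero on the special fibre, because $\theta(\one_\Lambda)$ has constant term $1$. By (H3) it is therefore an isomorphism.

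Choose a product $k$ of primes in $\Sigma$ such that $\varphi=\varphi_\Sigma\otimes\one_\Lambda^\Sigma$ is a function on $k^{-1}\Lambda/k\Lambda$. The functions $(\one_\Lambda)_P$ with $kP=0$ form an $\cO$-basis of the $\cO$-valued functions on this group. The corresponding sections $\vartheta((\one_\Lambda)_P;kz)$ of $[k]^\ast\cL$ are translates of $\vartheta(\one_\Lambda;kz)$ by elements of finite order of the theta group. They belong to distinct characters of $\mathcal B[k]$, so they are linearly independent on every fibre. Thus $\vartheta(\varphi;kz)$ is a section of $[k]^\ast\cL\otimes\pi^\ast\omega^4$ that vanishes identically on no fibre. Its values at finitely many points of $\ell'$-power order have no common zero. These values are series $\theta(\varphi_P)$ with $\alpha\in k\Lambda[1/\ell']$ and $\alpha'\in k\fa\Lambda[1/\ell']$, and such a $\varphi_P$ differs from $\varphi$ only at $\ell'$.
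\end{proof}

Let $\chi_0$ be as in \S\ref{subsec:SSC} and let $\fX$ be the set of its Galois conjugates. In the group ring over $\Z_{(p)}$ of any finite quotient of $T/K^1$, let $e$ be the sum of the idempotents of all characters $\nu$ with $\nu_0\in\fX$. The map $t\mapsto\theta(t\varphi)$ factors through such a quotient, so we may put
\[
\theta^0(\varphi)=\theta((1-e)\varphi).
\]
We record two properties of these series.

\begin{enumerate}
\item[(Z1)] The form $\theta^0(\one_\Lambda)$ has level one and no zero on the boundary of $\cX(N)$. Indeed, each cusp is $\gamma^{-1}\infty$ for some $\gamma\in\SL_2(F)$ in the $p$-adic closure of $\Gamma(1)$. The constant term there is $(\gamma\one_\Lambda)(0)$, a $p$-adic unit by the Iwasawa decomposition.
\item[(Z2)] Let $\ell\neq p$ and let $t\neq1$ lie in a pro-$\ell$ subgroup of the $\ell$-component of $T$ on which $\chi_0$ is trivial. Then $e(1-t)=0$. So $\theta^0(\varphi)=\theta(\varphi)$ if the $\ell$-component of $\varphi$ is $1-t$ applied to the characteristic function of a small ball. By adding such an $\ell$ to $\Sigma$, we see that Lemma \ref{lem:zeros} also holds for $\theta^0$.
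\end{enumerate}

\subsection{A Petersson product}
Equip $\hat K$ with the form $Q=b\mathrm N$. Let $W\subset\hat K$ be a $K$-line on which $Q$ takes values in $F$ and is negative at exactly one embedding $\sigma_i$. Put $\beta(t)=\int_t^\infty\exp(-u)\,du/u$ and
\begin{align*}
\xi_W(\varphi)&=\frac{\sqrt{-1}}2\sum_{x\in W}\varphi(x)\exp(-4\pi y_i|\sigma_iQ(x)|)\,q^{Q(x)}\,\frac{d\bar\tau_i}{y_i},\\
\xi^\ast_W(\varphi)&=-\sum_{0\neq x\in W}\varphi(x)\beta(4\pi y_i|\sigma_iQ(x)|)\,q^{Q(x)}.
\end{align*}
Then $\xi_W(\varphi)$ is a $\bar\partial$-closed form of weight one, and $\gamma^\ast\xi_W(\varphi)=\xi_W(\gamma^{-1}\varphi)$. The idempotent $e$ kills all constant terms. Hence $\xi_W(e\varphi)$ is rapidly decreasing and equals $\bar\partial\xi_W^\ast(e\varphi)$.

Now suppose that $\sigma_1(b)<0$, and write $\xi'$ for the forms attached to $-b$. The groups $\Gamma(N)$ are the same for $b$ and $-b$. Fix an ideal $\fc$ and an odd prime $l$ that splits completely in $K$ and is prime to $b$ and $\fc$. Let $S$ consist of the archimedean places and the divisors of $\fc$, and put $G=T/K^1U_{l\fc}$. For $l\mid N$ put
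\[
\langle\xi,\xi'\rangle=(2\pi i)^{-2}[\Gamma(l):\Gamma(N)]^{-1}\int_{Y(N)}\xi\wedge\xi'\wedge\Omega.
\]

\begin{prop}\label{prop:Petersson}
There are finitely many $\Z$-valued $U_{l\fc}$-invariant functions $\varphi_\mu,\varphi_\mu'$ such that $\Phi=\sum\varphi_\mu\otimes\varphi'_\mu$ is $\Gamma(l)$-invariant and the following holds. For characters $\chi,\chi'$ of $G$ of order greater than $2$, the number
\[
P(\chi,\chi')=\sum_\mu\Big\langle\sum_{t\in G}\chi(t)\xi_K(\varphi_\mu(t\,\cdot)),\ \sum_{t\in G}\chi'(t)\xi'_K(\varphi'_\mu(t\,\cdot))\Big\rangle
\]
vanishes unless $\chi'=\chi^{\pm1}$. If $\chi$ is unramified at $l$, then, with a sign independent of $\chi$,
\[
P(\chi,\chi^{-1})=\pm|G|\prod_{\fl\mid l}(l-\chi(\fl))\cdot\lim_{s\to0}s^{-2}L_S(s,\chi).
\]
\end{prop}

\begin{proof}
We first take any $\Phi=\otimes\Phi_v$ with the stated invariance. Put
\[
\Psi(x)=\sum_{t\in T/U_{l\fc}}\chi'(t)\Phi(x,tx).
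\]
Up to sign, $P(\chi,\chi')$ is $|bO_F|d_F^{1/2}$ times the integral over $Y(l)$, for the hyperbolic measure, of a rapidly decreasing function $h$. Since $K^1\cap U_{l\fc}=1$, the constant term of $h$ is
\[
h_0(y)=y_1y_2\sum_{t\in G}(\chi\chi')(t)\sum_{x\in K^\times}\Psi(tx)\exp\Big(-4\pi\sum_i|\sigma_i(b\mathrm Nx)|y_i\Big).
\]
Let $\epsilon>1$ be a sufficiently divisible power of a totally positive unit of $F$. By the Rankin--Selberg method, $2\log\epsilon$ times the mean value of $h$ is the residue at $s=1$ of
\[
\int_{\R_+^2/\epsilon^{2\Z}}h_0(y)(y_1y_2)^{s-1}d^\times y=\frac{\Gamma(s)^2}{(4\pi)^{2s}|bO_F|^s}\sum_{t\in G}(\chi\chi')(t)\sum_{x\in K^\times/\epsilon^\Z}\frac{\Psi(tx)}{|xO_K|^{s}}.
\]
The double sum is a linear combination of the integrals $\int_{\hat K^\times}\Psi\nu|\cdot|^s$, for Hecke characters $\nu$ of finite order with $\nu|_T=\chi\chi'$. Writing $t=\lambda/\bar\lambda$ with $\lambda$ primitive, we see that almost all Euler factors of this integral are those of
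\[
L(s,\nu)L(s,\nu^c\chi')/L(2s,\nu|_F),\qquad\text{where }\nu^c(\lambda)=\nu(\bar\lambda),\quad\chi'(\lambda)=\chi'(\lambda/\bar\lambda).
\]
The other factors are holomorphic for $\mathrm{Re}(s)>0$. A pole at $s=1$ requires $\nu=1$ or $\nu=\chi'$, that is, $\chi'=\chi^{-1}$ or $\chi'=\chi$. This proves the first claim.

Let $\chi'=\chi^{-1}$. Only $\nu=1$ contributes, and the double sum has residue $|G|(2\pi)^2\cdot2\log\epsilon\cdot\int\Psi$. Here $\hat O_K$ has volume $d_K^{-1/2}$, and $\int\Psi$ is the product of the local integrals, interpreted by analytic continuation of $L(s,\chi')/\zeta_F(2s)$. By Siegel's formula, $Y(l)$ has volume $[\Gamma(1):\Gamma(l)]\,d_F^{3/2}\zeta_F(2)\pi^{-2}$. Hence
\begin{equation}\label{eqn:Rallis}
P(\chi,\chi^{-1})=\pm|G|\,[\Gamma(1):\Gamma(l)]\,\frac{d_F^2\zeta_F(2)}{(2\pi)^2}\int\Psi.
\end{equation}

For $\ff\mid\fc$ let $O_\ff^\sharp$ be the trace dual of $O_\ff$ over $O_F$. It has volume $d_K^{1/2}|\ff|d_F^{-2}$. Away from $l$, let $\Phi_\ff$ be the characteristic function of the $b$-modular lattice
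\[
\{(x,x')\in O_\ff^\sharp\times O_\ff^\sharp\mid x-x'\in O_\ff\}.
\]
Locally write $O_{\ff,v}=O_{F,v}[\alpha]$ and $t=\lambda/\bar\lambda$, where $\lambda=a+a'\alpha$ with $a,a'$ coprime. Then $O_{\ff,v}^\sharp=(\alpha-\bar\alpha)^{-1}O_{\ff,v}$ and $t-1=a'(\alpha-\bar\alpha)/\bar\lambda$. Either $a'$ or $\lambda$ is a unit. In both cases
\[
\int\Phi_{\ff,v}(x,tx)\,dx=\mathrm{vol}(O_{\ff,v}^\sharp)\,|\mathrm N\lambda|_v.
\]
Put $Z_\ff(s)=\int_{\hat K^\times}\one_{O_\ff}\chi|\cdot|^s$, where $\hat O_\fc^\times$ has volume $1$. If we used the same lattice at $l$ and summed over $T/U_\fc$, we would thus find $\int\Psi=d_K^{1/2}|\ff|d_F^{-2}Z_\ff(1)/\zeta_F(2)$.

At the two places $v\mid l$ we instead take $\Phi_{\ff,v}=\varphi\otimes\varphi$, where $\varphi$ is the characteristic function of $(1+l\Z_l)\times\Z_l\subset K_v$. A partial Fourier transform shows that $\varphi$ is $\Gamma(l)$-invariant. This replaces the local factor $(1-l^{-2})L_v(1,\chi)$ by $l^{-1}$. Moreover, $[\Gamma(1):\Gamma(l)]=l^2(l^2-1)^2$. So for $\Phi_\ff$ formula \eqref{eqn:Rallis} gives
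\[
\pm|G|\prod_{\fl\mid l}(l-\chi(\fl))\cdot\frac{d_K^{1/2}|\ff|}{(2\pi)^2}Z_\ff(1).
\]
By Tate's functional equation for $\one_{O_\ff}$, the last factor is $\lim_{s\to0}s^{-2}Z_\ff(s)$.

Finally, for $v\mid\fc$ the non-units of $O_{\fc,v}$ form the set $\varpi_vO_{\fc/v,v}$. Therefore $L_S(s,\chi)=\sum_{\mathfrak e\mid\fc}\mu(\mathfrak e)|\mathfrak e|^{-2s}Z_{\fc/\mathfrak e}(s)$, with the M\"obius function $\mu$. We take $\Phi=\sum_{\mathfrak e\mid\fc}\mu(\mathfrak e)\Phi_{\fc/\mathfrak e}$.
\end{proof}

\section{Units in ring class fields}\label{sec:units}

Let $L=L_\fc$, and let $b$ again be any element of negative norm. Put
\[
\cM=e(\Z_{(p)}\otimes L^\times),\qquad\cE=e(\Z_{(p)}\otimes O_L^\times).
\]
Both $\cM$ and $\cM/\cE$ are free over $\Z_{(p)}$. By Lemma \ref{lem:Baker} the family $(\Log_w)_w$ is injective on $\Qb\otimes\cM$.

\subsection{Shimura curves}
Let $B=K\oplus Kj$ be the quaternion algebra with $j^2=-b$, so that $\mathrm N(a+a'j)=\mathrm Na+b\mathrm Na'$. We recall the following from \cite[\S3.1]{YZZ}. There is a tower of projective curves $\Sh_U$ over $F$, indexed by the compact open subgroups $U\subset\hat B^\times$, with a right action of $\hat B^\times$. Its complex points at $\sigma_i$ are $B_i^\times\backslash\HH^\pm\times\hat B^\times/U$, where $\hat B_i\simeq\hat B$ and $\sigma_i$ is the only real place at which $B_i$ splits. The limit of the tower has a point $x$ fixed by $K^\times$. It is defined over $K^{\mathrm{ab}}$, and the Artin symbol of $\lambda\in\hat K^\times$, suitably normalized, sends $x$ to $x\lambda$.

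Fix embeddings $\iota_i:K^{\mathrm{ab}}\to\C$ that induce $w_i$ and extend $\sigma_i$. For $\iota\in\iota_i\circ\Gal(K^{\mathrm{ab}}/K)$ we normalize the uniformization so that $\iota(x)=[z_0,1]$. Then $B_i$ becomes a subalgebra $B_\iota=K\oplus W_\iota j$ of $\hat B$, and $K^\times$ fixes $z_0$. Changing $\iota$ by the Artin symbol of $\lambda$ multiplies $W_\iota$ by $\bar\lambda/\lambda$.

For $U_\fc$-invariant $\varphi$, the form $\xi_{W_\iota}(\varphi)$ thus depends only on the place $w$ of $L$ induced by $\iota$. We call it $\xi_w(\varphi)$. We have $\xi_{gw}(\varphi)=\xi_w(\varphi(t_g\,\cdot))$, where $g\mapsto t_g$ is our identification of $\Gal(L/K)$ with $T/K^1U_\fc$, up to inversion. By Hasse's norm theorem we may choose $x$ such that $W_{\iota_i}=K$ for the index $i$ with $\sigma_i(b)<0$.

\subsection{Green functions}

\begin{prop}\label{prop:primitive}
Let $\cS_0\subset\cS(\hat V)$ and $\cS_1\subset\cS(\hat K,b\mathrm N)^{U_\fc}$ be admissible. There is a bilinear map that assigns to $\Z$-valued $\varphi_0\in\cS_0$ and $\varphi\in\cS_1$ a series $u(\varphi_0,\varphi)=\sum_{m\gg0}u_mq^m$ with $u_m\in\cM$, and has the following property. For every archimedean place $w$, the functions
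\[
H_w(\varphi_0,\varphi)=\theta^0(\varphi_0)\,\xi^\ast_w(e\varphi)+\Log_wu(\varphi_0,\varphi),
\]
extended $\C$-bilinearly, are rapidly decreasing and satisfy $H_w(\varphi_0,\varphi)|\gamma=H_w(\gamma^{-1}\varphi_0,\gamma^{-1}\varphi)$ in weight $5$ for all $\gamma\in\Gamma(1)$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to divisors of degree zero.} We may multiply by theta series of $K^\perp$. So it suffices to treat $(K,\mathrm N)$ in place of $V$, in weight $2$. We view $\varphi_0\otimes\varphi$ as a function on $\hat B=\hat K\oplus\hat Kj$, on which $T\times T$ acts. Left and right multiplication by $s\in T$ are $(s,s)$ and $(s,s^{-1})$.

If $\nu_0\notin\fX$ and $\nu_0'\in\fX$, then $\nu_0\nu_0'$, $\nu_0/\nu_0'$ and $\nu_0'$ are non-trivial. Hence, in the group ring over $\Z_{(p)}$ of any finite quotient of $(T/K^1)^2$, the idempotent $(1-e)\otimes e$ lies in the ideal generated by the products
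\[
(1-(s,s))(1-(s',s'^{-1}))(1-(1,t)),\qquad s,s',t\in T.
\]
Fix $s,s',t$, and let $\cS'$ be the image under $1-(1,t)$ of a $T\times T$-translate of $\cS_0\otimes\cS_1$. Each $\Phi\in\cS'$ is invariant under conjugation by $\hat O_\fc^\times$. All its $\SL_2(F)$-translates vanish on $\hat K$. Put
\[
\tilde\Phi(\delta)=\Phi(\delta)-\Phi(s^{-1}\delta)-\Phi(\delta s')+\Phi(s^{-1}\delta s'),
\]
and $R(a+a'j)=|\sigma_i(b\mathrm Na')|$ on $B_\iota$. It suffices to find $u_m(\Phi)\in L^\times$, additive in $\Z$-valued $\Phi$, such that
\begin{equation}\label{eqn:goal}
-\sum_{\delta\in B_\iota}\tilde\Phi(\delta)\beta(4\pi y_iR(\delta))\,q^{\mathrm N\delta}+\sum_{m\gg0}\Log_w(u_m(\Phi))\,q^m
\end{equation}
is rapidly decreasing and $\Gamma(1)$-equivariant of weight $2$. At the end we apply $e$ to the coefficients $u_m$. This replaces each $H_w$ by a linear combination of the $H_{gw}$ with the same non-holomorphic part.

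\emph{Step 2: the numbers $u_m$.} Let $U_0\subset\hat B^\times$ be a small principal congruence subgroup, normalized by $\hat O_\fc^\times$, under which $\cS'$ is bi-invariant. By Chevalley's theorem there is an open subgroup $U_1\subset\hat O_F^\times$ with $F^\times\cap U_1\subseteq(F^\times\cap U_0)^2$. Put $U=\{u\in U_0\mid\mathrm Nu\in U_1\}$. Then the component of $\Sh_U(\C)$ through $\iota(x)$ is $\Gamma\backslash\HH$, where $\Gamma$ is the group of elements of norm one in $B_\iota\cap U$. This group acts freely. The other components have the same shape.

For $m\gg0$ define a Hecke correspondence over $F$ by
\[
Z(m,\Phi)(P)=\sum_{\gamma\in U\backslash\hat B^\times,\ \mathrm N\gamma\in m\mathrm N(U)}\Phi(\gamma)\,[P\gamma^{-1}].
\]
It preserves the geometric components. By strong approximation it is $[z]\mapsto\sum\Phi(\delta)[\delta z]$ on $\Gamma\backslash\HH$, where $\delta$ runs over the elements of norm $m$ in $\Gamma\backslash B_\iota$.

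Choose integral combinations $Z_1,\dots,Z_d$ of the $Z(m,\Phi)$ whose images form a basis of the group that all $Z(m,\Phi)$ generate in the endomorphism ring of the Jacobian. Write
\[
Z(m,\Phi)=\sum_kc_k(m,\Phi)Z_k+Z^0(m,\Phi),
\]
where $Z^0(m,\Phi)$ kills the Jacobian. By the modularity of special cycles in cohomology (\cite{KM}; see also \cite[Theorem 3.17]{YZZ}), each series $f_k(\Phi)=\sum_m c_k(m,\Phi)q^m$ is a cusp form of weight $2$, and $f_k(\Phi)|\gamma=f_k(\gamma^{-1}\Phi)$.

The divisors $D_1=[x]-[xs]$ and $D_2=[x]-[xs']$ have degree zero and lie on one component. As $\Phi$ vanishes on $\hat K$, the divisors $D_1$ and $Z(m,\Phi)D_2$ are disjoint. Write $Z^0(m,\Phi)D_2=\mathrm{div}(f)$ and put $u_m(\Phi)=f(D_1)\in K^{\mathrm{ab}}$. Translation by $\lambda\in\hat F^\times\hat O_\fc^\times$ is an automorphism of $\Sh_U$ that commutes with all $Z(m,\Phi)$. It acts on $D_1$ and $D_2$ like the Artin symbol of $\lambda$. Hence $u_m(\Phi)\in L^\times$.

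\emph{Step 3: modularity.} Write $\tau$ and $y$ for $\tau_i$ and $y_i$. For $z=\alpha z_0$ and $z'=\alpha'z_0$ with $\alpha,\alpha'\in\SL_2(\R)$, put $R=R(\alpha^{-1}\delta\alpha')$ and
\[
\Theta(z,z')=\sum_{\delta\in B_\iota}\Phi(\delta)k_\delta,\qquad k_\delta=y\exp(-4\pi yR)\,q^{\mathrm N\delta}.
\]
This Siegel theta function has weight $0$ in $\tau$ and is holomorphic of weight $2$ in the other variable. It is rapidly decreasing, uniformly in $z$ and $z'$. By strong approximation, evaluating at $(D_1,D_2)$ amounts to evaluating at $(z_0,z_0)$ with $\tilde\Phi$ in place of $\Phi$.

Let $\mu=\sigma_i(\mathrm N\delta)$ and $u(z,z')=|z-z'|^2/(4\,\mathrm{Im}\,z\,\mathrm{Im}\,z')$. Then $R=\mu\,u(z,\delta z')$ if $\mu>0$, and $R=|\mu|(1+u(z,\delta\bar z'))$ if $\mu<0$. In both cases the hyperbolic Laplacian $\Delta_z$ acts on functions of $R$ by $\phi\mapsto(R(R+\mu)\phi')'$. A direct computation now gives
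\begin{equation}\label{eqn:Laplace}
4y^2\partial_{\bar\tau}\partial_\tau k_\delta=\Delta_zk_\delta,\qquad 2\sqrt{-1}\,\partial_\tau k_\delta=-\Delta_z\beta(4\pi yR)\,q^{\mathrm N\delta}\quad(R\neq0).
\end{equation}
Let $g$ be a Green function for $D_1$ on $\Gamma\backslash\HH$, with singularity $-\log|z-P|^2$ at a point $P$ of multiplicity one. Thus $\Delta g=-4\pi\delta_{D_1}$. Put
\[
H=-\frac{2\sqrt{-1}}{4\pi}\,\partial_\tau\int_{\Gamma\backslash\HH}g(z)\,\Theta(z,D_2)\,d\mathrm{vol}(z).
\]
This function is rapidly decreasing and equivariant of weight $2$. The sum of $\Phi(\delta)\beta(4\pi yR)$ over all $\delta$ of norm $m$ has the singularities of a Green function for $Z(m,\Phi)[z']$ if $m\gg0$, and is smooth otherwise. So \eqref{eqn:Laplace} and Green's formula give
\[
H=-\sum_{\delta}\tilde\Phi(\delta)\beta(4\pi yR(\delta))\,q^{\mathrm N\delta}+\sum_{m\gg0}g(Z(m,\Phi)D_2)\,q^m.
\]
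By the symmetry of Green functions, $g(\mathrm{div}\,f)=\Log_wf(D_1)$. Therefore \eqref{eqn:goal} equals $H-\sum_kg(Z_kD_2)f_k(\Phi)$, which has the required properties.
\end{proof}

\subsection{Finite places}

\begin{lemma}\label{lem:finite}
Let $v$ be a finite place of $F$, and let $\varphi_0$ and $\varphi$ be $\Z$-valued and factorizable at $v$. Assume one of the following.
\begin{enumerate}
\item[(a)] The algebra $B_v$ is a division algebra and $\varphi_v(0)=0$.
\item[(b)] The place $v$ splits in $K$ and $b$ is a unit at $v$. Moreover $\varphi_v=\one_{O_K}$, and $\varphi_{0,v}$ is the product of $\one_{O_K}$ and a function on $K_v^\perp$.
\end{enumerate}
Then the choices above can be made so that $\ord_{v'}u(\varphi_0,\varphi)$ is a holomorphic modular form of weight $5$, of some level, for each place $v'\mid v$ of $L$.
\end{lemma}

\begin{proof}
By weak approximation, the elements of $T$ in Step 1 may be chosen with trivial component at $v$. Then $\Phi=\Phi_v\otimes\Phi^v$, and $\Phi^v$ vanishes on $\hat K^v$. We take $U=U_vU^v$.

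Embed $K^{\mathrm{ab}}$ into $\C_v$ and let $g$ be a N\'eron function for $D_1$. It is locally constant on the complement of $D_1$ in $\Sh_U(\C_v)$. Suitably scaled, it satisfies $g(\mathrm{div}\,f)=\ord_{v'}f(D_1)$. As the $f_k(\Phi)$ are cusp forms, it suffices to show that
\begin{equation}\label{eqn:local}
\sum_{m\gg0}g(Z(m,\Phi)D_2)\,q^m
\end{equation}
is a modular form of weight $2$.

In case (b), $\Phi_v$ is the characteristic function of a maximal order, and we take $U_v$ to be its unit group. For small $U^v$ the curve has good reduction at $v$, and the coverings obtained by shrinking $U^v$ are \'etale on the smooth models \cite{Ca}. We claim that $xt$ and $xt'\gamma^{-1}$ have distinct reductions if $t,t'\in T$ and $\Phi(\gamma)\neq0$. Then \eqref{eqn:local} vanishes.

Let $\mathfrak v$ be the prime of $K$ below $v'$, and let $k$ generate a positive power of $\mathfrak v$. Some $\sigma$ in the decomposition group acts on $x$ by the id\`ele which is $k$ at $\mathfrak v$ and $1$ elsewhere. As $K^\times$ fixes $x$, it also acts by the unit id\`ele $k'$ which is $1$ at $\mathfrak v$ and $k^{-1}$ elsewhere. After replacing $k$ by a power, $k'$ and $\gamma k'\gamma^{-1}$ lie in $U$. Then $\sigma$ fixes both points and acts on their lifts to the tower through these two elements. If the reductions agree, \'etaleness shows that the prime-to-$v$ parts of these elements are conjugate under $U^v$, modulo the centre. Comparing norms and traces, and noting that $k$ has non-zero trace, we see that the central factor is $1$. Hence $\gamma^v\in U^v\hat K^{v\times}$, and $\Phi(\gamma)=0$. This proves the claim.

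In case (a), the support of $\Phi_v$ is a finite union of cosets $U_v\gamma_0$ that are disjoint from $K_v$. Fix one and put $x'=xt'\gamma_0^{-1}$, where $t'\in\{1,s'\}$. We claim that the closure of $x'\hat B^{v\times}$ in $\Sh_U(\C_v)$ does not meet $D_1$.

As $K_v^\times/F_v^\times$ is compact, all these points are rational over one finite extension $E$ of $K_v$. For large $E$, an element of the inertia group of $E$ with Artin symbol $\lambda\in K_v^\times$ acts on the lifts of $D_1$ through $\lambda\in U_v$. It acts on the lifts of $x'\hat B^{v\times}$ through $\gamma_0\lambda\gamma_0^{-1}\in U_v$. By Krasner's lemma, the Galois action on the fibres of a finite \'etale covering is locally constant on $\Sh_U(E)$. Suppose the claim fails. We apply this to the coverings obtained by shrinking $U_v$ and use compactness. Then some element of $U_v\gamma_0$ centralizes an open subgroup of $K_v^\times$ modulo the centre. Such an element lies in $K_v^\times$, a contradiction.

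Let $B'$ be the totally definite quaternion algebra that splits at $v$ and agrees with $B$ at the other finite places. The Cherednik--Drinfeld uniformization \cite{Va} has the form
\[
\Sh_U(\C_v)=B'^\times\backslash(\mathcal D_{U_v}\times\hat B^{v\times}/U^v),
\]
compatibly with Hecke operators away from $v$, where $B_v'^\times$ acts continuously on $\mathcal D_{U_v}$. Write $x'=[z,g_0]$. Since $B'^\times$ is dense in $B_v'^\times$, the claim shows that $h(\alpha)=g([\alpha_vz,\alpha^v])$ is a locally constant function on $B'^\times\backslash\hat B'^\times$. This space is quasi-compact, so $h$ is right invariant under $U'U^v$ for some small compact open $U'\subset B_v'^\times$.

The point $x'$ contributes to the $m$-th coefficient of \eqref{eqn:local} only if $m\in\mathrm N(U_v\gamma_0)$. The contribution is then a fixed multiple of
\[
\sum_{\gamma\in U^v\backslash\hat B^{v\times},\ \mathrm N\gamma\in m\mathrm N(U^v)}\Phi^v(\gamma)\,h(g_0\gamma^{-1}).
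\]
Write $\mathrm N(U_v\gamma_0)$ as a disjoint union of sets $\mathrm N(\gamma_kU')$ with $\gamma_k\in B_v'^\times$. Up to a constant, the terms with $m\in\mathrm N(\gamma_kU')$ are the Fourier coefficients of
\[
\int_{B'^1\backslash\hat B'^1}h(\alpha g_0\gamma_k)\sum_{\delta\in B'}(\one_{\gamma_kU'}\otimes\Phi^v)(g_0^{-1}\alpha^{-1}\delta g_0)\,q^{\mathrm N\delta}\,d\alpha,
\]
where $B'^1$ is the group of norm one. This is a finite linear combination of theta series of the definite form $(B',\mathrm N)$.
\end{proof}

\subsection{Coherent cohomology classes}

\begin{prop}\label{prop:classes}
Let $\varphi$ be $\Z$-valued and $U_\fc$-invariant. For sufficiently divisible $N$ there is a unique
\[
a(\varphi)\in H^1(X(N)_\Q,\omega(-D))\otimes\cM
\]
such that $\Log_wa(\varphi)$ is the class of $\xi_w(e\varphi)$ for all $w$. Its image in $H^1(X(N)_\Q,\omega)\otimes\cM$ lies in $H^1(X(N)_\Q,\omega)\otimes\cE$.
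\end{prop}

\begin{proof}
Uniqueness holds even over $\Qb$, by Lemma \ref{lem:Baker}. By (Z1) and (Z2) there are finitely many forms $f_\alpha=\theta^0(\varphi_\alpha)$, with rational coefficients and without common zero on $X(N)$. Put $u_\alpha=u(\varphi_\alpha,\varphi)$, $H_{\alpha,w}=H_w(\varphi_\alpha,\varphi)$ and
\begin{equation}\label{eqn:cocycle}
a_{\alpha\beta}(\varphi)=f_\alpha u_\beta-f_\beta u_\alpha.
\end{equation}
Then $\Log_wa_{\alpha\beta}=f_\alpha H_{\beta,w}-f_\beta H_{\alpha,w}$ is a holomorphic cusp form for every $w$.

Choose a rational basis $h_k$ of the space of these cusp forms that is dual to the Fourier coefficients at certain exponents $m_k$. If we subtract from $a_{\alpha\beta}$ the sum of the $h_k$ times its coefficients at $m_k$, the result is killed by all $\Log_w$ and so vanishes. Hence $a_{\alpha\beta}$ is a finite sum of rational cusp forms tensored with elements of $\cM$. Now $\bar\partial(H_{\alpha,w}/f_\alpha)=\xi_w(e\varphi)$ where $f_\alpha\neq0$. By (H2), the \v Cech cocycle $a_{\alpha\beta}/(f_\alpha f_\beta)$ defines $a(\varphi)$, for a suitable sign convention.

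For the last claim fix a finite place $v$ of $F$ and a character $\chi$ with prime-to-$p$ part in $\fX$. We work in the direct limit $\mathbf H$ of the groups $H^1(X(N)_{\Qb},\omega)$, whose transition maps are injective. Let $a_\chi(\varphi)$ be the component of $a(\varphi)$ that belongs to $\xi_w(e_\chi\varphi)$. We must show that $\ord_{v'}a_\chi(\varphi)=0$ for all $v'\mid v$ and all $\Qb$-valued $\varphi$.

By Lemma \ref{lem:Baker}, this means that the coordinates of the classes $\xi_K(e_\chi\varphi)$ in a basis of $\mathbf H$ lie in $\Log_w(\Qb\otimes E)$. Here $E\subset L^\times$ is the group of elements that are units above $v$, and $w$ is any place at which $b$ is negative. Multiplying $b$ by a totally positive $b'$ replaces $\tau$ by $b'\tau$ in $\xi_K$. By (H1) this does not affect the assertion. So we may assume that $B_v$ is a division algebra if $v$ does not split in $K$, and that $b$ is a unit at $v$ if it does.

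Let $\varphi$ be as in Lemma \ref{lem:finite}. By that lemma and (Z2) we may arrange that the series $s_\alpha=\ord_{v'}u_\alpha$ is a modular form for a set of indices whose $f_\alpha$ have no common zero on $\HH^2$. As $f_\alpha s_\beta-f_\beta s_\alpha$ is always a cusp form, every $s_\beta$ is then a meromorphic modular form without poles on $\HH^2$. By Koecher's principle it is a holomorphic modular form. So $\ord_{v'}a(\varphi)$ is the coboundary of $(s_\beta/f_\beta)$, and vanishes in $\mathbf H$.

The functions $\varphi$ that satisfy the assertion form a subspace stable under $\SL_2(F)$, hence under $\SL_2(\hat F)$. If $v$ does not split, every Schwartz function on $K_v$ is the sum of one that vanishes at $0$ and one whose Fourier transform does, and we are done. If $v$ splits and $\chi_v\neq1$, the $\chi$-part of the group of divisors above $v$ is zero. If $v$ splits and $\chi_v=1$, then $a_\chi$ factors through the $K_v^1$-coinvariants of $\cS(K_v)$. A partial Fourier transform identifies these with the principal series of $\SL_2(F_v)$ unitarily induced from the trivial character. This representation is irreducible, and the image of $\one_{O_K}$ is non-zero and so generates it.
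\end{proof}

\section{Selmer groups}\label{sec:Selmer}

In this section $n\geq2$ is arbitrary, and we assume the hypothesis of Theorem \ref{thm:ES}. Let $\chi$ and $S$ be as in Proposition \ref{prop:reform}. We will show that $f_\chi$ is integral.

\subsection{Auxiliary characters}
Call a prime $\fr\notin S$ of $K$ \emph{harmless} if it is split over $F$, $|\fr|\equiv1\bmod p$ and $\chi_0(\fr)\neq1$. All sets of places below are stable under $\Gal(K/F)$. For $S'\supseteq S$ the objects of \S\ref{subsec:SSC} have the following properties.

\begin{enumerate}
\item[(E1)] The elements $\eta(\rho,S')$ and $m(\rho,S')$ are compatible with change of the ring $A$.
\item[(E2)] Adding to $S'$ two primes $\fq\neq\bar\fq$ at which $\rho$ is unramified multiplies both elements by $(1-\rho(\fq))(1-\rho(\fq)^{-1})$. Here the old module $P$ is a direct summand of the new one. For harmless primes this factor is a unit and the complex does not change.
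\item[(E3)] Let $I_v\subseteq A$ be the ideal generated by $\rho(G_{K_v})-1$. Then $\eta(\rho,S')\in\prod_vI_v\cdot\bigwedge^nP$, where $v$ runs over the places in $S_f$ that are not split over $F$.
\end{enumerate}

The first two follow from the norm relations \cite[Proposition 6.1]{Ru} and the localization triangle, whose third term at $\fq$ is $1-\rho(\fq)^{-1}:A\to A$.

For (E3) we add a harmless pair of large residue characteristic, and work in a field $L_\fc$ where $\fc$ has support $S_f'$. The product of the decomposition groups $D_v$ of the non-split $v\in S_f$ is then direct. Indeed, a relation comes from some $k\in K^\times$ such that $k/\bar k$ is a root of unity congruent to $1$ at the harmless primes, so that $k\in F^\times$. The norm element of each $D_v$ kills $\eta_{L_\fc,S'}$, because of the extra zero of the $L$-series. In a projective $\Z_p[\prod D_v]$-module, the common kernel of these norm elements is the submodule generated by the product of the augmentation ideals. This proves (E3).

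\begin{lemma}\label{lem:GW}
Let $\Sigma\supseteq S_f$ be a finite set of finite places. For $v\in\Sigma$ let $\psi_v:K_v^\times\to\Z/p^a$ be a character. Assume for each $v$ that $\mu_{p^a}\subset K_v$ or that $\psi_v$ is twice such a character. Then there is a character $G_K\to\Z/p^a$ with these local components that ramifies only in $\Sigma$ and at harmless primes.
\end{lemma}

\begin{proof}
Consider the finite group of all $x\in K^\times/K^{\times p^a}$ whose valuations outside $\Sigma$ are divisible by $p^a$. By class field theory we need a finite set of harmless primes outside $\Sigma$ such that $\sum\psi_v(x)=0$ for each $x$ that is a $p^a$-th power at all of them.

The character $\chi_0$ is non-trivial of order prime to $p$ on the Galois group of the CM-field $K(\mu_{p^a})$. By Chebotarev's theorem we can therefore exclude every $x$ that is not a $p^a$-th power in $K(\mu_{p^a})$. For the remaining $x$ we have $x^2\in K^{\times p^a}$, because $2$ kills $H^1(K(\mu_{p^a})/K,\mu_{p^a})$ \cite[\S9.1]{NSW}. Thus each $\psi_v(x)$ vanishes.
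\end{proof}

Subtracting from such a character its conjugate under $\Gal(K/F)$ gives a ring class character. We will only prescribe $\psi_v\neq0$ at one place of a split pair. The ring class character then has components $\pm\psi_v$ at that pair, and is trivial at the other places in $\Sigma$.

\subsection{A divisibility}
Let $O$ be the ring of integers of a finite extension of $\Q_p(\chi)$, with uniformizer $\varpi$ and residue field $\mathbb F$. For $v\in S_f$ let $\rho_v:G_{K_v}\to O^\times$ be the product of $\chi$ and an unramified character congruent to $1$. Let $c_v\neq0$ generate the ideal generated by $\rho_v(G_{K_v})-1$. Put $c=\prod c_v$, and let $c'$ be the product over the non-split places only.

\begin{prop}\label{prop:bound}
Suppose that $c\varpi$ divides $p^k$. Let $\rho:G_K\to(O/p^k)^\times$ be a ring class character that lifts the reduction of $\chi_0$ and is congruent to $\rho_v$ at each $v\in S_f$. Suppose that it is unramified outside a set $S'$ consisting of $S$ and harmless primes. Then $c\,\eta(\rho,S')$ is congruent modulo $p^k/c$ to a multiple of $c'm(\rho,S')$.
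\end{prop}

We first choose auxiliary primes. Put $M=\mathbb F(1)\otimes\chi_0^{-1}$ and $T_v=O(1)\otimes\rho_v^{-1}$, so that $H^2(K_v,T_v)=O/c_v$. Fix $a\geq1$, and let $L'$ be obtained by adjoining $\mu_{p^a}$ to the field cut out by $\rho$. Let $Q$ be a finite set of primes $q\nmid p$ of $F$, away from $S'$, that split completely in $L'$. For each of them fix an isomorphism $(\log,\ord):F_q^\times/F_q^{\times p^a}\to(\Z/p^a)^2$. At both primes $\fq\mid q$ we have $H^1(K_\fq,M)=F_q^\times\otimes\mathbb F$.

For a point $z=((x_q:y_q))_q$ of the scheme $(\mathbb P^1_{\mathbb F})^Q$, with residue field $\kappa$, we define $\Sel_z\subseteq H^1(K,M)\otimes\kappa$ by the following local conditions:
\begin{itemize}
\item the image of $H^1(K_v,T_v)$ at $v\in S_f$;
\item the kernel of $x_q\log+y_q\ord$ at both primes above $q\in Q$;
\item the classes of units at all other finite places.
\end{itemize}
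Let $\Sel_z^\ast$ be the dual Selmer group. Each finite local condition has dimension $\dim H^0(K_v,M)$, plus $[K_v:\Q_p]$ if $v\mid p$. So the Greenberg--Wiles formula gives
\begin{equation}\label{eqn:Wiles}
\dim\Sel_z=n+\dim\Sel_z^\ast.
\end{equation}

Suppose that $\Sel^\ast_z=0$ at the generic point, and put $s=|Q|$. Then the Selmer group with no condition at $Q$ has dimension $n+2s$. The conditions at $Q$ form a $2s\times(n+2s)$ matrix $\mathbf M$ of linear forms in variables $X_q,Y_q$, whose corank at $z$ is $\dim\Sel_z^\ast$.

\begin{lemma}\label{lem:primes}
Let $r$ be the dimension of the dual Selmer group for $Q=\emptyset$. For every $a$ there is a set $Q$ with $|Q|\leq3r$ such that $\Sel_z^\ast=0$ at all points $z$ of codimension at most one. The maximal minors of $\mathbf M$ are then coprime.
\end{lemma}

\begin{proof}
Let $Q$ be given, and let $z$ have codimension at most one. Suppose that $0\neq y\in\Sel_z^\ast$. By \eqref{eqn:Wiles} we can choose independent $u_1,u_2\in\Sel_z$ that are specializations of elements of the Selmer group at the generic point.

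The abelian group $\Gal(L'/K)$ acts non-trivially on $M$ and on its Kummer dual. So restriction is injective, and we view $u_1,u_2,y$ as homomorphisms $G_{L'}\to\kappa$. Let $u_1^c,u_2^c$ be the conjugates under an element of $G_F\setminus G_K$. Since $\chi_0^2\neq1$, the group $G_K$ acts on the $u_i$ and on the $u_i^c$ by different characters. So these four maps are linearly independent.

Hence $\delta=u_1u_2^c-u_2u_1^c$ has a non-zero polar form. It is a non-zero polynomial function of degree two on a finite elementary abelian quotient of $G_{L'}$, through which we may assume that $y$ factors. Such a function is non-zero on at least a quarter of all points, by the minimum distance of Reed--Muller codes. The image of $y$ is a vector space over $\mathbb F_p(\chi_0)$, so $\ker y$ has index at least $4$. Moreover, $\delta$ vanishes at the identity. Thus there is a $\sigma$ with $\delta(\sigma)\neq0$ and $y(\sigma)\neq0$. Let $q'$ be a new prime with Frobenius $\sigma$.

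Both at $z$ and at the generic point, the Selmer group now surjects onto the sum of the unramified classes at the two primes above $q'$. By global duality, relaxing the condition at $q'$ does not enlarge the dual Selmer group at these points. For the set $Q\cup\{q'\}$ this has two consequences.
\begin{itemize}
\item At the generic point of the fibre above $z$, the dual Selmer group consists of the classes in $\Sel_z^\ast$ that vanish at $q'$. It does not contain $y$.
\item If the old dual Selmer group vanishes at the generic point, then the new one vanishes on the whole generic fibre.
\end{itemize}
At the generic point of any other fibre the dimension does not increase, as we see by specializing to $x_{q'}=0$.

After at most $r$ steps the generic dual Selmer group vanishes. A non-zero maximal minor of $\mathbf M$ then has degree at most $2r$. So the sum of $\dim\Sel_z^\ast$ over the points of codimension one is at most $2r$, and at most $2r$ further steps suffice.
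\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
Choose $a$ such that $(1+X)^{p^a}\equiv1$ modulo $(p^k,X^{6r+2})$. Choose $Q$ as in Lemma \ref{lem:primes}, and put $s=|Q|$ and $\Delta=\prod_{q\in Q}(\Z/p^a)^2$. Lemma \ref{lem:GW} gives a ring class character $\psi:G_K\to\Delta$ that is trivial at $S_f$, equals $\pm(\log,\ord)$ into the $q$-th factor at the primes above $q$, and otherwise ramifies only at harmless primes. By (E2) we may assume that these lie in $S'$.

Put $R=(O/p^k)[\Delta]$, with augmentation ideal $J$. Then $R/J^{2s+2}$ is a truncated polynomial ring in variables $X_q,Y_q$. Let $C$, $\eta$ and $m$ be attached to $\rho\psi$ and $S'\cup Q$.

Let $C'$ be the mapping fibre of the localization map
\[
C\to\bigoplus_{v\in S_f}R\Gamma(K_v,T_v)\otimes_O^{\mathbb L}R\to\bigoplus_{v\in S_f}(O/c_v)[-2]\otimes_O^{\mathbb L}R.
\]
This map is surjective on $H^2$ by \eqref{eqn:H2}. Hence $C$ and $C'$ have representatives $\partial,\partial':P\to R^d$, where $\partial$ arises from $\partial'$ by multiplying one coordinate by $c_v$ for each non-unit $c_v$. So $m=cm'$, where $m'$ is the vector of minors of $C'$. From now on we reduce modulo $p^k/c$. Then $\eta\in\bigcap^nC'$.

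The group $H^1(C'\otimes^{\mathbb L}\mathbb F)$ is the Selmer group with no condition at $Q$. So a minimal representative of $C'$ has ranks $n+2s$ and $2s$. By \eqref{eqn:H2}, the module $H^2(C')/J$ surjects onto the sum of the $2s$ local groups $H^2$ at $Q$, which is free over $R/J$. Thus the minimal differential has entries in $J$. Its linear part modulo $\varpi$ is the Bockstein map for $\psi$. At a prime above $q$ this is the cup product with $\psi$, which is $\pm(X_q\log+Y_q\ord)$ by local class field theory. So the linear part lifts $\mathbf M$, up to signs.

Consider this linear part as a matrix over the polynomial ring with coefficients in $O/(p^k/c)$. We claim that its vector of minors generates the common kernel of the contractions. Over $\mathbb F[X_q,Y_q]$ this holds because the kernel has rank one and the minors are coprime. The general case follows by induction on the length of the coefficient ring: subtract a multiple of the vector of minors and divide by $\varpi$.

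Apply the claim to the homogeneous component of $\eta$ of lowest degree, if this degree is at most $2s$. As the minors have degree $2s$, we find
\[
\eta\equiv f m'\pmod{J^{2s+1}}
\]
for some $f\in O/(p^k/c)$. Some coefficient of $m'$ in degree $2s$ is a unit. So (E3) shows that $c'$ divides $f$. Moreover $c\eta\equiv fm$ modulo $J^{2s+1}$.

Now set all $X_q=0$. Then $\psi$ becomes unramified at $Q$. By (E2), both $\eta$ and $m$ become the corresponding elements for $S'$ multiplied by $\prod_q(-Y_q^2/(1+Y_q))$. Comparing the coefficients of $\prod_qY_q^2$ gives $c\,\eta(\rho,S')=f\,m(\rho,S')$ up to a unit.
\end{proof}

\subsection{Removing the split places}

\begin{prop}\label{prop:integral}
The number $f_\chi$ is integral.
\end{prop}

\begin{proof}
Put $\Lambda=\Z_p[\chi][[t]]$. For each $a$, Lemma \ref{lem:GW} gives a ring class character $\psi_a:G_K\to\Z/p^a$ that ramifies only at harmless primes. We take it to be $\pm2\ord$ at the split places in $S_f$ and trivial at the others. Then $\rho_a=\chi\cdot(1+t)^{\psi_a}$ takes values in $\Lambda/((1+t)^{p^a}-1)$.

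By (E1) and (E2), the complex of $\rho_a$ has a representative that lifts a fixed minimal representative of $C(\chi,S)$. After scaling by a unit, its element $\eta$ lifts $\eta(\chi,S)$. We lift the differentials and these elements to $\Lambda$ and pass to a convergent subsequence. In the limit we obtain $\partial:\Lambda^{d+n}\to\Lambda^d$, with vector of minors $m$, and an element $\eta$ killed by all contractions. As $m(0)\neq0$, we have $\eta=fm$ for some $f$ in the fraction field of $\Lambda$ with $f(0)=f_\chi$.

Let $t_0\in\Qb_p$ with $|t_0|<1$. For each $k$ and all large $a$ we may specialize $\rho_a$ at $t_0$ modulo $p^k$. The local characters $\rho_v$, and hence the numbers $c_v$, depend only on $t_0$. We apply Proposition \ref{prop:bound} and let $k$ tend to infinity. For all but finitely many $t_0$ this gives
\[
|f(t_0)|\leq\prod_{v\in S_f\text{ split}}|c_v|^{-1}.
\]
Since $\chi$ is ramified at $v$, the number $|c_v|$ is bounded below independently of $t_0$. So $f$ has no pole in the open unit disc, and $f\in\Lambda[1/p]$ by the Weierstrass preparation theorem. For split $v$, the number $c_v$ also divides $\zeta(1+t_0)^2-1$ for a fixed root of unity $\zeta$. Hence $|c_v|\to1$ as $|t_0|\to1$. So the Gauss norm of $f$ is at most $1$, and $f\in\Lambda$.
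\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:RS}]
It suffices to treat $e\eta_{L,S}$ for each set $\fX$. Choose $\fc$ with support $S_f$ such that $L\subseteq L_\fc$, and choose $b$ with $\sigma_1(b)<0<\sigma_2(b)$.

Let $\tilde K$ be the Galois closure of $K(\mu_p)$ over $\Q$. This is a CM-field, so $\chi_0$ is non-trivial on $G_{\tilde K}$. Its conjugates under $G_\Q$ have at most two different kernels there, and a group is not the union of two proper subgroups. So there is a large prime $l\equiv1\bmod p$ that splits completely in $K$ and satisfies $\chi_0(\fl)\neq1$ for all $\fl\mid l$.

We apply \S\ref{sec:units} to the field $L_{l\fc}$, with group $G$, for both $b$ and $-b$. We mark the objects for $-b$ with a prime. With the functions of Proposition \ref{prop:Petersson} put
\[
\Xi=[\Gamma(l):\Gamma(N)]^{-1}\sum_\mu\Tr_{X(N)}\big(a(\varphi_\mu)\cup a'(\varphi'_\mu)\big).
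\]
The cup product factors through $H^1(X(N),\omega)$ in either variable. So Proposition \ref{prop:classes} gives $\Xi\in\Q\otimes\cE\otimes\cE$. By (H2) we have
\begin{equation}\label{eqn:entries}
\Xi(w,w')=\pm\sum_\mu\langle\xi_w(e\varphi_\mu),\xi'_{w'}(e\varphi'_\mu)\rangle.
\end{equation}

\emph{Integrality.} Let $N'$ be a multiple of $l$ that is prime to $p$. Let $\varphi_0$ be a $\Z$-valued $\Gamma(N')$-invariant function with component $\one_\Lambda$ at $p$, and let $h$ be a modular form of level $N'$ over $\cO$. Put
\[
f=\sum_{\gamma}\theta^0(\gamma^{-1}\varphi_0)\cdot h|\gamma,\qquad u_f(\varphi)=\sum_{\gamma}u(\gamma^{-1}\varphi_0,\varphi)\cdot h|\gamma,
\]
where $\gamma$ runs over $\Gamma(N')\backslash\Gamma(l)$. The functions $\gamma^{-1}\varphi_0$ are $\cO$-valued. So $f$ is a form of level $l$ over $\cO$, and $u_f(\varphi)$ has coefficients in $\cO\otimes\cM$ for $\Z$-valued $\varphi$. By Proposition \ref{prop:primitive}, the function $f\xi_w^\ast(e\varphi)+\Log_wu_f(\varphi)$ is rapidly decreasing and $\Gamma(l)$-equivariant in $\varphi$. The same holds for $f=\theta^0(\one_\Lambda)$ and $u_f=u(\one_\Lambda,\cdot)$. We define $u_f'$ likewise.

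These forms $f$ have no common zero on $\cX(l)$. On the boundary this is (Z1). Above any other closed point, (Z2) provides a point of $\cY(N')$ at which some $\theta^0(\varphi_0)$ does not vanish. By ampleness we can choose $h$ that is non-zero there and vanishes at the other points of the fibre. The covering is \'etale, so the trace $f$ does not vanish at the given point.

Choose finitely many such $f_\alpha$ without common zero. Define $a_{\alpha\beta}$ and $a'_{\alpha\beta}$ by \eqref{eqn:cocycle}. As in the proof of Proposition \ref{prop:classes}, they are finite sums of cusp forms over $\Qb$ tensored with elements of $\cM$. By uniqueness they give cocycles for $a(\varphi)$ and $a'(\varphi')$. They are $\Gamma(l)$-equivariant in $\varphi$ and $\varphi'$, because this is true after applying each $\Log_w$. Since $\Phi$ is $\Gamma(l)$-invariant,
\[
C_{\alpha\beta\gamma}=\sum_\mu a_{\alpha\beta}(\varphi_\mu)\otimes a'_{\beta\gamma}(\varphi'_\mu)
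\]
is a cusp form of level $l$. Its Fourier coefficients lie in $\cO\otimes\cM\otimes\cM$. By (H3), the quotients $C_{\alpha\beta\gamma}/(f_\alpha f_\beta^2f_\gamma)$ form a \v Cech cocycle on $\cX(l)$ with values in $\omega^2(-D)\otimes\cM\otimes\cM$. Its pullback to $X(N)$ represents $\sum a(\varphi_\mu)\cup a'(\varphi_\mu')$, so its trace is $\Xi$. By \S\ref{subsec:HMS} we get $\Xi\in\cO\otimes\cM\otimes\cM$. As $\cM/\cE$ is free, it follows that $\Xi\in\cE\otimes\cE$.

\emph{The regulator.} Let $\Xi'\in\cE\otimes\cE$ be the average of $(g\otimes g^{-1}c_{w_2})\Xi$ over all $g\in G$ of order prime to $p$. Let $\Xi'_{\chi,\chi'}$ be its component under $e_\chi\otimes e_{\chi'}$. It vanishes unless $\chi$ and $\chi'$ have the same prime-to-$p$ part, which lies in $\fX$. In that case \eqref{eqn:entries} gives
\[
\Xi'_{\chi,\chi'}(w_1,w_1)=0,\qquad\Xi'_{\chi,\chi'}(w_1,w_2)=\pm|G|^{-2}P(\chi,\chi'^{-1}),
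\]
where we identify $G$ with $T/K^1U_{l\fc}$ by $g\mapsto t_g$. The first equality holds because $d\bar\tau_1\wedge d\bar\tau_1=0$.

The case $\chi'=\chi^{-1}$ does not occur. So if $\chi'\neq\chi$, both numbers vanish by Proposition \ref{prop:Petersson}. Dirichlet's unit theorem then gives $(\Log_{w_1}\otimes1)\Xi'_{\chi,\chi'}=0$, and Lemma \ref{lem:Baker} gives $\Xi'_{\chi,\chi'}=0$. Hence $(g\otimes1)\Xi'=(1\otimes g)\Xi'$ for all $g\in G$.

Let $u_1,u_2$ be a basis of $e_\chi(\Qb\otimes\cE)$. The symmetric part of $\Xi'_{\chi,\chi}$ is a binary quadratic form over $\Qb$ that vanishes at $(\Log_{w_1}u_1,\Log_{w_1}u_2)$. The ratio of these two numbers is transcendental by Lemma \ref{lem:Baker}. So the form is zero, and $\Xi'$ is antisymmetric.

By \eqref{eqn:tensor}, the tensor $\Xi'$ defines an element of $\Z_{(p)}\otimes\bigcap^2E_{L_{l\fc}}$, with $\chi(\Reg\Xi')=\pm|G|^{-1}P(\chi,\chi^{-1})$. Its norm to $L$ is again an integral tensor. By Proposition \ref{prop:Petersson} this norm is
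\[
\pm\prod_{\fl\mid l}(l-\mathrm{Fr}_\fl)\cdot e\eta_{L,S}.
\]
By the choice of $l$, the product is a unit of $e\Z_{(p)}[\Gal(L/K)]$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ES}]
The strong Stark conjecture holds for rational-valued characters \cite[Chapitre II, \S\S6--7]{Ta}. So we may assume that $\chi^2\neq1$. Proposition \ref{prop:reform}, applied to a prime that does not divide the order of $\chi$, gives Stark's conjecture for $\chi$.

Now let $p$ be arbitrary, and let $d(\chi)$ be the valuation of $A(\chi)q(\check\chi)^{-1}$. The sum of the Galois conjugates of $\chi$ is rational-valued, so that $\sum_\sigma d(\chi^\sigma)=0$. If $\chi_0^2=1$, then $\Q(\chi)$ has only one prime above $p$, and all $d(\chi^\sigma)$ are equal. If $\chi_0^2\neq1$, then by Propositions \ref{prop:reform} and \ref{prop:integral} they are all non-negative or all non-positive. In both cases they all vanish.
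\end{proof}

Theorem \ref{thm:main} follows from Theorems \ref{thm:RS} and \ref{thm:ES}.

\begin{proof}[Proof of Corollary \ref{cor:main}]
The strong Stark conjecture is compatible with sums and induction of characters. A representation $G_F\to\mathrm O_2(\R)$ with totally odd determinant is induced from a ring class character of the CM-field cut out by the determinant. So (1) follows from Theorem \ref{thm:main} and \cite{Ni, DKS}. Every irreducible character of $\Gal(L/F)$ is either of this kind or linear of order at most $2$. Hence (2) follows from the equivalence of the strong Stark conjecture with the equivariant Tamagawa number conjecture for a maximal order \cite[\S3]{BF}.
\end{proof}

\end{document}
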